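# Positive Recurrence of Weakly Reversible Stochastic Reaction Networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every weakly reversible stochastic reaction network with mass-action kinetics is non-explosive and positive recurrent on each communicating class. This is the positive recurrence conjecture of Anderson and Kim. There is no restriction on the number of species, the number of linkage classes, the orders of the reactions or the rate constants. We also show that every stationary distribution on a class has tails at least as light as Poisson tails, to leading order in the exponent, and that mean hitting times grow at most polynomially in the initial state. The results persist under state-dependent perturbations of the rates of sub-polynomial size.

The proof uses a time-scale separation resembling one that Gupta and Walton used for load balancing. Scarce species play the part of their idle servers. We confine the reaction rates to a band and average over the fast motion, uniformly over that band.

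**Keywords:** reaction networks, weak reversibility, positive recurrence, stochastic averaging, Lyapunov functions

## 1. Introduction

This paper concerns the stability of stochastic reaction networks. These Markov chains count molecules of finitely many species, which are consumed and produced in fixed batches. They are the standard model of chemical kinetics at low copy numbers, and they include networks of infinite-server queues.

A network is *weakly reversible* if every reaction can be undone by a chain of reactions in its reaction graph. Anderson and Kim (2018) conjectured that this property alone implies positive recurrence, whatever the rate constants. As far as we know, the conjecture has been established only for special families, which we review in Sections 2.3 and 3.

A main obstacle lies at the boundary of the state space. When some species is absent, every available reaction may increase the population. A restoring drift then appears only after averaging over the brief periods in which that species is present.

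Gupta and Walton (2019) meet the same situation in a many-server queue under Join-the-Shortest-Queue. There the number of idle servers is of order one and fluctuates quickly, yet it determines the drift of the total queue length. They hold the slow variable fixed, bound the rates of the fast variable above and below, and read off the drift from the averaged fast process. Our averaging step for reaction networks resembles this argument. Our contributions are as follows.

1. *We prove the positive recurrence conjecture.* The proof covers all weakly reversible networks and allows the rate constants to vary with the state.
2. *We obtain the best possible universal tail exponent.* In stationarity, the total population $|X|$ satisfies $\mathbb E\exp\{(1-\varepsilon)|X|\log(1+|X|)\}<\infty$ for every $\varepsilon>0$.
3. *We bound the time to return from a large state.* The mean hitting time of a fixed state is at most polynomial in the initial population, with a degree that depends only on the reaction graph.

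### 1.1. Outline

Section 2 defines the model and the scaling. Section 3 reviews earlier work and identifies the ideas that we borrow. Section 4 states the theorem and explains it heuristically. Section 5 discusses its scope, and Section 6 concludes. The proof is in Appendix A, and three standard lemmas are collected in Appendix B.

## 2. Reaction Network Model

There are $d$ species. The state is a vector $x\in\mathbb Z_+^d$ with total population $|x|=\sum_i x_i$. There are $R$ *reactions* $y\to y'$, where $y\ne y'$ belong to a finite set $\mathcal Y\subset\mathbb Z_+^d$ of *complexes*.

The *reaction graph* has the complexes as vertices and the reactions as arrows. The network is *weakly reversible* if every arrow lies on a directed cycle.

### 2.1. Kinetics

Reaction $y\to y'$ is *enabled* at $x$ if $x\ge y$ coordinatewise. It then moves the state to $x-y+y'$ at a rate $q_{y\to y'}(x)>0$. Otherwise its rate is zero. The generator is
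$$\mathcal L f(x)=\sum_{y\to y'}q_{y\to y'}(x)\,\big[f(x-y+y')-f(x)\big].$$

Under *mass-action kinetics*, an enabled reaction has rate
$$q_{y\to y'}(x)=\kappa_{y\to y'}\prod_{i=1}^d\frac{x_i!}{(x_i-y_i)!},\qquad \kappa_{y\to y'}>0. \tag{1}$$
We assume only that, for each reaction,
$$\log q_{y\to y'}(x)=\sum_{i=1}^d y_i\log(1+x_i)+o(\log|x|)\qquad\text{as }|x|\to\infty,\ x\ge y. \tag{2}$$
Each factor of the falling factorial in (1) lies between $(1+x_i)/(1+y_i)$ and $1+x_i$. So (1) implies (2), with a bounded error.

In a weakly reversible network, a transition $z+y\to z+y'$ can be undone by following a cycle through $y\to y'$ while leaving $z$ untouched. Hence every communicating class is closed.

### 2.2. Logarithmic Scaling Regime

For a large parameter $L$, define the *exponents*
$$\theta^L_i(x)=\frac{\log(1+x_i)}{L},\qquad\text{and let}\qquad \Theta=\{\phi\in[0,1]^d:\ \max_i\phi_i=1\}.$$
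When $|x|$ is of order $e^L$, the vector $\theta^L(x)$ is close to some $\phi\in\Theta$. By (2), an enabled reaction $y\to y'$ then has rate roughly $e^{L\phi\cdot y}$, so different reactions run on different time scales.

A species with $\phi_i=0$ is *scarce*. Its count has little effect on the size of a rate, but it decides whether the reaction is enabled. Scarce species are the counterpart of idle servers.

### 2.3. Comparison with other stability conditions

Table 1 lists the main classes of weakly reversible networks for which positive recurrence was known. A network is *binary* if $|y|\le2$ for all complexes. A *linkage class* is a component of the reaction graph.

| Additional assumption | Reference |
|---|---|
| Complex-balanced rate constants | Anderson, Craciun and Kurtz (2010); Anderson et al. (2018) |
| Binary, with further structural conditions | Anderson and Kim (2018) |
| Binary, one linkage class, and a multiple of each species is a complex | Anderson, Cappelletti and Kim (2020) |
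| Reaction vectors span one dimension | Wiuf and Xu (2020) |
| Two species | Announced by Agazzi, Anderson, Cappelletti and Mattingly |
| None | Theorem 1 |

*Table 1. Conditions under which weak reversibility gives positive recurrence.*

## 3. Literature Review

**Reaction Network Models.** Weak reversibility and complex balance go back to Horn and Jackson (1972). Complex-balanced networks have stationary distributions of Poisson product form (Anderson, Craciun and Kurtz 2010). For other rate constants no such formula is available in general. Xu, Hansen and Wiuf (2024) study stationary tails in one dimension. Fan, Kim and Yuan (2024) show that the boundary can make mixing polynomially slow.

**Methods for Stability Analysis.** The results for binary networks use an entropy-like Lyapunov function together with the tier decomposition of Anderson (2011). Agazzi and Mattingly (2020) patch together local Lyapunov functions in two-species examples.

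For the deterministic equations, Craciun, Nazarov and Pantea (2013) build invariant polygons whose normals are adapted to the dominant monomials. Craciun (2015) proposes such surfaces in all dimensions. The idea of a polyhedral barrier in Section A.6 comes from this work. We use none of its results.

**Time-Scale Separation.** Averaging over a fast discrete component is used for loss networks by Hunt and Kurtz (1994), and for reaction networks by Kang and Kurtz (2013). Our averaging resembles the version of Gupta and Walton (2019), in which the fast rates are known only to lie within a band.

Their fast process is a single queue, which can be bounded by monotone coupling. Ours need not be monotone or recurrent, and it may have many time scales. We therefore use a corrector, in the manner of the perturbed test functions of Kushner (1984).

**Energy Barriers.** Barrier heights and nested valleys are classical tools for finite chains with exponentially small rates (Freidlin and Wentzell 1998, Hajek 1988). Our valleys may be unbounded. We control them with Dickson's lemma and a monomial order, as in the theory of Gröbner bases. The link between reversible counter systems and that theory appears in Mayr and Meyer (1982).

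## 4. Positive Recurrence under Weak Reversibility

Let $\tau_{x^\circ}$ denote the hitting time of a state $x^\circ$.

**Theorem 1.** *Consider a weakly reversible network whose rates satisfy (2), for instance mass-action rates with arbitrary positive constants. Let $\mathcal C$ be any communicating class.*

*(i) The chain on $\mathcal C$ is non-explosive and positive recurrent.*

*(ii) Its stationary distribution $\pi$ satisfies, for every $\varepsilon>0$,*
$$\sum_{x\in\mathcal C}\pi(x)\exp\{(1-\varepsilon)|x|\log(1+|x|)\}<\infty .$$

*(iii) There is a number $p$, depending only on the reaction graph, such that for every $x^\circ\in\mathcal C$,*
$$\sup_{x\in\mathcal C}\frac{\mathbb E_x\tau_{x^\circ}}{(1+|x|)^p}<\infty .$$

### 4.1. Heuristic Derivation of Theorem 1

This subsection is motivation only. Consider the network
$$\emptyset\ \underset{\kappa_2}{\overset{\kappa_1}{\rightleftarrows}}\ A+B,\qquad B\ \underset{\kappa_4}{\overset{\kappa_3}{\rightleftarrows}}\ 2B,$$
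started with $n$ molecules of $A$ and none of $B$. The only enabled reaction increases both counts, so every increasing function has positive drift.

Now hold the count of $A$ at $n$. A molecule of $B$ appears at rate $\kappa_1$ and disappears at rate about $\kappa_2n$. It is therefore present for a fraction $\kappa_1/(\kappa_2n)$ of the time. While present it duplicates at rate $\kappa_3$, and the extra copy soon removes one $A$. The averaged drift of $A$ is about $-\kappa_1\kappa_3/(\kappa_2n)$, which is negative.

In general, suppose that $\theta^L(x)\approx\phi$. Assign the *height* $\phi\cdot z$ to a transition $z+y\to z+y'$. Its rate is about
$$e^{L\phi\cdot y}=e^{L\phi\cdot x}\,e^{-L\phi\cdot z},$$
so the chain prefers transitions of low height. By weak reversibility, each transition can be undone by transitions of the same height.

Let $\beta(x)$ be the least height that must be crossed to travel from $x$ to the bottom of its class. In the example, with $\phi=(1,0)$, we have $\beta(n,0)=n+1$. Transitions of height at most $\beta(x)$ cannot increase $\beta$, and some sequence of them decreases it. Higher transitions are much slower. We therefore expect $\beta$ to decrease on average.

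Two points need care. First, the fast motion may carry the chain far along a valley, away from any given exit. We show that suitable exits recur throughout the valley. Second, each $\phi$ gives its own Lyapunov function, valid in a neighbourhood of $\phi$ whose size we do not control. We show that finitely many of these functions can always be combined.

## 5. Informal Discussion of the Scope of Theorem 1

**Q1.** How precisely must the rates be known?

**Q2.** Can the tail bound be improved?

**Q3.** Can weak reversibility be relaxed?

**A1.** Only the asymptotics (2) matter. Each rate constant may be replaced by an arbitrary function of the state that is bounded away from zero and infinity. It may also be multiplied by any power of $\log(2+|x|)$.

**A2.** Not in general. The network $\emptyset\rightleftarrows A$ with unit rate constants has a Poisson stationary law with mean one. By Stirling's formula, the sum in Theorem 1(ii) diverges for this law when $\varepsilon=0$.

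**A3.** The usual relaxation in the deterministic theory is to endotactic networks, and it fails here. Anderson, Cappelletti, Kim and Nguyen (2020) give strongly endotactic networks that are transient or explosive.

## 6. Conclusion

Weak reversibility implies positive recurrence, tails no heavier than Poisson to leading order, and polynomial hitting times. The proof averages over the fast motion on each time scale, using only upper and lower bounds on the rates.

Our constants come from compactness and Dickson's lemma, so they are not explicit. It would be useful to find the best degree $p$ in Theorem 1(iii). We make no claim about the deterministic permanence and global attractor conjectures. Concentrations can tend to zero, which produces negative exponents, whereas our construction relies on $\theta^L(x)\ge0$.

## Appendix A. Proof of Theorem 1

### A.1. Additional Notation

The theorem is immediate for finite classes. Fix an infinite class $\mathcal C$ and $\varepsilon\in(0,1)$.

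The letter $C$ denotes constants that may change from line to line. They depend only on the reaction graph, on $\varepsilon$, and on $\phi$ when $\phi$ is fixed. Thresholds in the phrase "for large $L$" may also depend on the rates and on $\mathcal C$.

An *edge* is a pair $e=(z,y\to y')$ with $z\in\mathbb Z_+^d$. It leads from $z+y$ to $z+y'$. For $w\in\mathbb Z_+^d$, write $e+w=(z+w,y\to y')$. Translating a path by $w$ gives another path.

In Sections A.3–A.5 we fix $\phi\in\Theta$ and give $e$ the height $h(e)=\phi\cdot z$. Two states are *joined* by a set of edges if they are connected by a path in that set. The path may be empty, and directions are ignored. By weak reversibility, any path can be replaced by a directed path with the same set of heights.

Write $x\prec x'$ if $\phi\cdot x<\phi\cdot x'$, or if these numbers are equal and $x$ is lexicographically smaller. This total order is translation invariant. It extends the coordinatewise order, so it well-orders $\mathbb Z_+^d$ by Lemma 1.

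Order the edges by applying $\prec$ to $z$, and break ties by a fixed numbering of the reactions. This is a translation-invariant well-order, along which heights are nondecreasing.

Let $x_*$ be the $\prec$-least state in the class of $x$. Put $\beta(x_*)=\phi\cdot x_*$. For $x\ne x_*$, define the *barrier*
$$\beta(x)=\min\{t:\ x\text{ is joined to }x_*\text{ by edges of height at most }t\}.$$
For $t>\phi\cdot x_*$, we then have
$$\beta(x)\le t\iff x\text{ is joined to }x_*\text{ by edges of height}\le t, \tag{3}$$
and the same holds with both inequalities strict.

### A.2. Outline of the Proof

There are four steps.

- Proposition 1 shows that $\beta(x)-\phi\cdot x$ takes finitely many values. So only finitely many relative time scales occur.
- Proposition 2 averages over these time scales, one at a time. Proposition 3 turns the result into a Lyapunov function that is valid when $\theta^L(x)$ is near $\phi$.
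- Proposition 4 selects finitely many vectors $\phi$ and assigns weights to them, so that the dominant ones are always valid.
- Section A.7 sums the weighted functions over $\phi$ and $L$, and applies the Foster–Lyapunov criterion.

### A.3. Finiteness of Relative Barriers

**Proposition 1.** *The function $\beta(x)-\phi\cdot x$ takes finitely many values on $\mathbb Z_+^d$.*

*Proof.* For $x\ne x_*$, let $e(x)$ be the least edge $e$ such that $x$ is joined to some state $x'\prec x$ by edges $\preceq e$. A simple path of this kind uses $e(x)$ exactly once. Hence:

$(\ast)$ Using only edges $\prec e(x)$, one endpoint of $e(x)$ is joined to $x$, and the other is joined to a state $\prec x$.

Write $z(x)$ for the first component of $e(x)$. The *type* of $x$ is the pair consisting of $z(x)-x$ and the reaction of $e(x)$.

*Step 1: there are finitely many types.* Suppose not. By Lemma 1 in $\mathbb Z_+^{2d}$, there are states $x^1,x^2$ of different types, with the same reaction, such that
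$$x^2=x^1+u,\qquad e(x^2)=e(x^1)+v,\qquad u,v\in\mathbb Z_+^d.$$
The types differ, so $u\ne v$. Translating the path for $x^1$ by $u$ shows that $e(x^2)\preceq e(x^1)+u$. Therefore $v\prec u$.

Now translate $(\ast)$ for $x^1$ by $v$. Using edges $\prec e(x^2)$, both endpoints of $e(x^2)$ are joined to states $\preceq x^1+v$, and $x^1+v\prec x^2$. By $(\ast)$ for $x^2$, one of these endpoints is joined to $x^2$ by such edges. So $x^2$ is joined to a smaller state by edges $\prec e(x^2)$. This contradicts the definition of $e(x^2)$.

*Step 2: finitely many moves suffice.* The states of a given type have finitely many coordinatewise minimal elements. Choose a path as in the definition of $e(\cdot)$ for each of them.

Every $x\neq x_*$ equals $\bar x+w$ for a minimal state $\bar x$ of its type and some $w\in\mathbb Z_+^d$. Equality of types gives $e(x)=e(\bar x)+w$. Translating the chosen path, we obtain a finite set $U\subset\mathbb Z^d$ such that every $x\ne x_*$ is joined by edges $\preceq e(x)$ to a state $x+u\prec x$ with $u\in U$. We keep in $U$ only moves that are used, so $\phi\cdot u\le0$ for all $u\in U$.

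*Step 3: the barrier.* Starting from $x\neq x_*$, repeat these moves. Since $\prec$ is a well-order, we obtain a finite sequence $x=x^0\succ x^1\succ\dots\succ x^k=x_*$. We claim that
$$\beta(x)=\max_{i<k}h(e(x^i)). \tag{4}$$

Concatenating the paths gives the inequality $\le$. For the converse, suppose that $h(e(x^j))\le\beta(x)$ for all $j<i$, where $i<k$. Then $x^i$ is joined to $x$, and hence to $x_*\prec x^i$, by edges of height at most $\beta(x)$. Thus $h(e(x^i))\le\beta(x)$, and (4) follows by induction.

By Step 1, $h(e(x))-\phi\cdot x$ lies in a fixed finite subset of some interval $[-D_0,D_0]$. Let $i$ attain the maximum in (4). Then $h(e(x^i))\ge h(e(x^0))$, so
$$0\le\phi\cdot x-\phi\cdot x^i\le 2D_0.$$
This difference is a sum of terms from the finite set $\{-\phi\cdot u:u\in U\}\subset[0,\infty)$. Only finitely many such sums lie in $[0,2D_0]$. Hence
$$\beta(x)-\phi\cdot x=\big[h(e(x^i))-\phi\cdot x^i\big]-\big[\phi\cdot x-\phi\cdot x^i\big]$$
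takes finitely many values. ∎

Let $D=\max_x|\beta(x)-\phi\cdot x|$. Define the finite set
$$\Lambda=\{0,1\}\cup\{\phi\cdot x-\beta(x)-\phi\cdot y:\ x\in\mathbb Z_+^d,\ y\in\mathcal Y\},$$
and let $g>0$ be the least distance between two of its elements. If $x$ is either endpoint of an edge $e$, then
$$h(e)-\beta(x)\in\Lambda. \tag{5}$$
Consequently, the barriers of the two endpoints of an edge are either equal or differ by at least $g$.

### A.4. Timescale Separation

Let $\lambda_1<\dots<\lambda_m=0$ be the nonpositive elements of $\Lambda$. Define the time scales $r_\ell=e^{L\lambda_\ell}$, and put $r_0=0$. Then $r_{\ell-1}\le e^{-gL}r_\ell$ and $r_m=1$.

We record heights relative to a reference height. Let
$$\Omega=\mathbb Z_+^d\times\{\lambda+\phi\cdot y:\ \lambda\in\Lambda,\ y\in\mathcal Y\}.$$
A point $(x,v)\in\Omega$ represents the state $x$ with reference height $t=\phi\cdot x-v$.

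For every edge $(z,y\to y')$ and every $1\le\ell\le m$, draw an *arc of rank $\ell$* from $(z+y,\lambda_\ell+\phi\cdot y)$ to $(z+y',\lambda_\ell+\phi\cdot y')$. It represents an edge of height $t+\lambda_\ell$. At most $R$ arcs leave any point. By weak reversibility, every arc lies on a directed cycle of arcs of its own rank.

Call $Y\subset\Omega$ *increasing* if $(x,v)\in Y$ implies $(x+w,v)\in Y$ for all $w\in\mathbb Z_+^d$. The second coordinate takes finitely many values. So, by Lemma 1, every ascending sequence of increasing sets is eventually constant.

Let $Y^\ell$ be the set of points from which $Y$ can be reached along arcs of rank at most $\ell$. In particular $Y^0=Y$. No arc of rank at most $\ell$ enters or leaves $Y^\ell$. If $Y$ is increasing, then so is $Y^\ell$.

The next proposition is our averaging principle. It constructs a single function that works for all rates within a factor $M$ of the nominal rates $1/r_j$.

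**Proposition 2.** *Let $Y\subset\Omega$ be increasing and let $0\le\ell\le m$. There is an integer $K\geq 0$, independent of $L$ and $M$, with the following property. Whenever $M\ge8R$ and $M^K\le e^{gL}$, there is a function $f:Y^\ell\to[0,M^Kr_\ell]$, vanishing on $Y$, such that:*

*(a) If $\omega\to\omega'$ is an arc in $Y^\ell$ of rank $j\le\ell$, then $|f(\omega')-f(\omega)|\le M^Kr_j$.*

*(b) If $\omega\in Y^\ell\setminus Y$, then for all choices of $\kappa_\alpha\in[1/M,M]$,*
$$\sum_{\alpha}\frac{\kappa_\alpha}{r_{j(\alpha)}}\big[f(\omega_\alpha)-f(\omega)\big]\le-1 .$$
*The sum is over the arcs $\alpha$ that leave $\omega$ and have rank $j(\alpha)\le\ell$, and $\omega_\alpha$ is the head of $\alpha$.*

*Proof.* We use induction on $\ell$, for all increasing sets at once. For $\ell=0$, take $f=0$. Note that if the statement holds with one value of $K$, it holds with every larger value.

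Let $\ell\ge1$. Put $E_0=Y$ and, for $k\ge0$,
$$Y_k=(E_k)^{\ell-1},\qquad E_{k+1}=Y_k\cup\{\omega:\ \text{some arc of rank }\ell\text{ leads from }\omega\text{ into }Y_k\}.$$
These sets are increasing, and they ascend to $Y^\ell$. Hence $Y_B=Y^\ell$ for some finite $B$, which does not depend on $L$ or $M$.

Call $Y_k\setminus Y_{k-1}$ *layer $k$*, with $Y_{-1}=\emptyset$. Arcs of rank less than $\ell$ do not change the layer.

For $0\le k\le B$, let $f_k$ be the function that the induction hypothesis gives for $E_k$ and rank $\ell-1$. Let $K'$ be a constant that works for all of them. Set
$$N=M^{K'+3},\qquad K=(K'+3)(2B+2),\qquad I_k=N^{2(B-k)+2},\qquad J_k=N^{2(B-k)+1}.$$
On layer $k$, define
$$f=r_\ell\,(I_1+\dots+I_k)+J_kf_k .$$
This function vanishes on $Y$. Its last term is small on the time scale $r_\ell$, because
$$0\le J_kf_k\le N^{2B+1}M^{K'}r_{\ell-1}\le M^Ke^{-gL}r_\ell\le r_\ell. \tag{6}$$
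It follows that $0\le f\le2N^{2B}r_\ell\le M^Kr_\ell$. This also proves (a) for arcs of rank $\ell$. For lower ranks, (a) holds because $J_kM^{K'}\le M^K$.

To prove (b), let $\omega\notin Y$ lie in layer $k$. By (6), an arc of rank $\ell$ leaving $\omega$ increases $f$ by at most
$$r_\ell\,(I_{k+1}+\dots+I_B+1)\le 2r_\ell J_k/N .$$
So any collection of such arcs contributes at most $2RMJ_k/N\le J_k/4$ to the sum in (b). There are two cases.

*Case 1: $\omega\notin E_k$.* By (b) for $f_k$, the arcs of lower rank contribute at most $-J_k$. The total is at most $-3J_k/4\le-1$.

*Case 2: $\omega\in E_k$.* Then $k\ge1$, and some arc of rank $\ell$ leads from $\omega$ into $Y_{k-1}$. By (6), it decreases $f$ by at least $r_\ell(I_k-1)\ge r_\ell I_k/2$. Its contribution is therefore at most
$$-I_k/(2M)=-M^{K'+2}J_k/2 .$$
By (a) for $f_k$, the arcs of lower rank contribute at most $RM^{K'+1}J_k\le M^{K'+2}J_k/8$. The total is at most $-\tfrac38M^{K'+2}J_k+J_k/4\le-1$. ∎

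### A.5. A Local Lyapunov Function

**Proposition 3.** *There are constants $\delta(\phi)>0$ and $C$, depending only on the reaction graph, $\phi$ and $\varepsilon$, such that the following holds for large $L$. There is a positive function $G=G_{L,\phi}$ on $\mathbb Z_+^d$ with*
$$\big|\log G(x)-(1-\varepsilon)L\,\phi\cdot x\big|\le CL\qquad\text{for all }x, \tag{7}$$
*and*
$$\mathcal LG(x)\le-e^{-CL}G(x)\qquad\text{for all }x\in\mathcal C\text{ with }\|\theta^L(x)-\phi\|_\infty\le\delta(\phi). \tag{8}$$

*Proof.* Define $Z\subset\Omega$ as follows. A point $(x,v)$, with reference height $t=\phi\cdot x-v$, lies in $Z$ if $x$ is joined by edges of height less than $t$ to some state $\bar x$ with $\phi\cdot\bar x<t-D$. Translation by $w$ adds $\phi\cdot w$ to $t$, to $\phi\cdot\bar x$ and to every height. So $Z$ is increasing.

Let $K$ be the constant of Proposition 2 for $Y=Z$ and $\ell=m$. With $\bar y=\max_{y\in\mathcal Y}|y|$, put
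$$a=(1-\varepsilon)L,\qquad M=\exp\Big\{\frac{\varepsilon gL}{K+2}\Big\},\qquad \delta(\phi)=\min\Big\{\frac12,\ \frac{\varepsilon g}{2(K+2)\bar y}\Big\}.$$
For large $L$, Proposition 2 supplies a function $f:Z^m\to[0,M^K]$. Extend it by zero to $\Omega$, and define
$$G(x)=e^{a\beta(x)}\Big[1+M^{-K}f\big(x,\ \phi\cdot x-\beta(x)\big)\Big].$$
Then $e^{a\beta}\le G\le2e^{a\beta}$, which gives (7).

Now let $x$ be as in (8). Put $t=\beta(x)$, $v=\phi\cdot x-t$ and $\omega=(x,v)$. Some coordinate of $\phi$ equals one, so $\phi\cdot x\ge e^{L/2}-1$. The state $x_*$ is fixed by $\mathcal C$ and $\phi$. Hence $t>\phi\cdot x_*+D$ for large $L$.

*Step 1: $\omega\in Z^m\setminus Z$.* Consider a point of $\Omega$ with reference height $t$ and state $x'\in\mathcal C$. We claim that it lies in $Z$ exactly when $\beta(x')<t$.

If it lies in $Z$, then $\beta(\bar x)\le\phi\cdot\bar x+D<t$, and (3) gives $\beta(x')<t$. Conversely, if $\beta(x')<t$, we may take $\bar x=x_*$. This proves the claim, and shows that $\omega\notin Z$.

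Follow a directed path from $x$ to $x_*$ with heights at most $t$, and stop at the first state whose barrier is less than $t$. By (3), all earlier states have barrier exactly $t$. By (5), the edges traversed are therefore represented by arcs. So $\omega\in Z^m$.

*Step 2: bounds on the rates.* For large $L$ we have $L/2-1\le\log|x|\le2L$. Also $\delta(\phi)\bar yL\le\frac12\log M$. By (2), for large $L$, each edge $e$ leaving $x$ has rate
$$\kappa_e\,e^{L\phi\cdot y}=e^{Lv}\,\kappa_e\,e^{-L\lambda(e)},\qquad \kappa_e\in[1/M,M].$$
Here $y$ is the source complex of $e$, and $\lambda(e)=h(e)-t\in\Lambda$.

*Step 3: edges with $\lambda(e)\le0$.* These edges correspond exactly to the arcs leaving $\omega$. Let such an edge lead to $x'$, and let its arc lead to $\omega'$. By (3), $\beta(x')\le t$. We claim that
$$G(x')\le e^{at}\big[1+M^{-K}f(\omega')\big].$$
If $\beta(x')=t$, this is an equality. Otherwise $\beta(x')\le t-g$ by (5), and then $G(x')\le2e^{at-ag}\le e^{at}$ for large $L$.

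By Proposition 2(b), these edges together contribute at most $-e^{Lv+at}M^{-K}$ to $\mathcal LG(x)$.

*Step 4: edges with $\lambda(e)>0$.* Here $\lambda(e)\ge g$. By (3), the new state has barrier at most $t+\lambda(e)$. Each such edge therefore contributes at most
$$e^{Lv}Me^{-L\lambda(e)}\cdot2e^{at+a\lambda(e)}\le 2Me^{Lv+at}e^{-\varepsilon gL}=2e^{Lv+at}M^{-K-1}.$$
There are at most $R\le M/8$ of them.

Adding the contributions from Steps 3 and 4 gives
$$\mathcal LG(x)\le-\tfrac12e^{Lv+at}M^{-K}\le-\tfrac14e^{-(D+g)L}G(x).$$
This proves (8). ∎

### A.6. Selecting Finitely Many Exponent Vectors

We know nothing about the regularity of $\phi\mapsto\delta(\phi)$. The next result needs none.

**Proposition 4.** *Let $\delta:\Theta\to(0,\infty)$ be any function. There are a finite set $\Phi\subset\Theta$, a constant $\eta\in(0,1)$, and numbers $b_\phi(L)$ for $\phi\in\Phi$, such that*
$$V_L(x)=\max_{\phi\in\Phi}\{\phi\cdot x+b_\phi(L)\}$$
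*has the following properties for large $L$.*

*(i) For all $x\in\mathbb Z_+^d$, $\ |x|\le V_L(x)\le|x|+e^{(1-\eta)L}$.*

*(ii) If $e^{L-2}\le|x|\le e^{L+2}$ and $\phi\cdot x+b_\phi(L)\ge V_L(x)-e^{\eta L}$, then $\|\theta^L(x)-\phi\|_\infty\le\delta(\phi)$.*

*Proof.* Let $\gamma(\phi)$ be the least distance between distinct values among $0,\phi_1,\dots,\phi_d$. By decreasing $\delta$, we may assume that it is invariant under permutations of the coordinates and that $\delta\le\gamma/4$.

Sort the coordinates of $x$ as $x_{(1)}\ge\dots\ge x_{(d)}$, and put
$$S_k=x_{(k)}+\dots+x_{(d)},\qquad s_k=\frac{\log(1+S_k)}{L}.$$
Then $s_k$ differs from the $k$th largest coordinate of $\theta^L(x)$ by at most $(\log d)/L$.

*Step 1: an induction over prefixes.* A *prefix* is a vector $P=(P_1,\dots,P_k)$ with $k\le d$ and $1=P_1\ge\dots\ge P_k\ge0$. For each prefix we construct a number $\rho(P)>0$, a finite nonempty set $\Phi(P)\subset\Theta$ of nonincreasing extensions of $P$, and functions
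$$A^P_\phi(x)=\sum_{j>k}(\phi_j-\phi_{j-1})S_j+b^P_\phi(L),\qquad W_P=\max_{\phi\in\Phi(P)}A^P_\phi .$$
For large $L$ they will satisfy:

(a) $0\le W_P\le e^{(P_k-2\rho(P))L}$ everywhere.

(b) If $|s_j-P_j|\le\rho(P)$ for all $j\le k$, and $A^P_\phi(x)\ge W_P(x)-e^{\rho(P)L}$, then $\|s-\phi\|_\infty\le\delta(\phi)/2$.

We use downward induction on $k$. If $k=d$ or $P_k=0$, there is only one nonincreasing extension $\phi$. Take $A^P_\phi=0$ and $\rho(P)=\delta(\phi)/2$. Property (b) holds because $s$ is nonnegative and nonincreasing.

Otherwise let $u=P_k>0$. Apply Lemma 2 to the function $v\mapsto\rho(P,v)$ on $[0,u]$. Writing $\rho_i=\rho(P,v_i)$, we obtain points
$$0=v_0<\sigma_1<v_1<\dots<\sigma_J<v_J=u,\qquad \sigma_i-v_{i-1}<\rho_{i-1},\qquad v_i-\sigma_i<\rho_i .$$
Let $\Phi(P)=\bigcup_i\Phi(P,v_i)$. For $\phi\in\Phi(P,v_i)$, define
$$A^P_\phi=\sum_{j=i+1}^J(v_j-v_{j-1})\big(e^{\sigma_jL}-S_{k+1}\big)+A^{(P,v_i)}_\phi .$$
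The first sum gives $S_{k+1}$ the coefficient $v_i-u=\phi_{k+1}-\phi_k$, as required. Choose $\rho=\rho(P)$ with
$$0<\rho<\min\{\rho_0,\dots,\rho_J,\ \sigma_1,\ (u-\sigma_J)/2\}.$$

Write $W_i=W_{(P,v_i)}$, and let $U_i$ be the maximum of $A^P_\phi$ over $\phi\in\Phi(P,v_i)$. We have $W_0=0$. For $i\ge1$, the induction hypothesis gives
$$0\le W_i\le e^{(v_i-2\rho_i)L}\le e^{(\sigma_i-\rho_i)L}. \tag{9}$$
Thus $W_P\ge U_J=W_J\ge0$. Also $W_P\le2e^{\sigma_JL}\le e^{(u-2\rho)L}$ for large $L$. This proves (a).

For (b), suppose that $\phi\in\Phi(P,v_i)$ satisfies its hypotheses. Then $U_j\le U_i+e^{\rho L}$ for every $j$. If $i<J$, take $j=i+1$ and use (9) to get
$$(v_{i+1}-v_i)\big(S_{k+1}-e^{\sigma_{i+1}L}\big)\le W_i+e^{\rho L}=o(e^{\sigma_{i+1}L}).$$
If $i>0$, take $j=i-1$ to get
$$(v_i-v_{i-1})\big(e^{\sigma_iL}-S_{k+1}\big)\le W_i+e^{\rho L}=o(e^{\sigma_iL}).$$
Hence $s_{k+1}\le\sigma_{i+1}+O(1/L)$ when $i<J$, and $s_{k+1}\ge\sigma_i-O(1/L)$ when $i>0$. For $i=J$ we use instead $s_{k+1}\le s_k\le u+\rho$, and for $i=0$ we use $s_{k+1}\ge0$.

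In all cases, $|s_{k+1}-v_i|\le\rho_i$ for large $L$. Moreover,
$$A_\phi^{(P,v_i)}\ge W_i-e^{\rho L}\ge W_i-e^{\rho_iL}.$$
So (b) for the prefix $(P,v_i)$ applies and gives the conclusion. The induction is complete.

*Step 2: permutations.* Take the prefix $P=(1)$. Let $\Phi$ consist of all permutations of the vectors in $\Phi(P)$. For $\phi\in\Phi$, let $\phi^\downarrow$ be its nonincreasing rearrangement, and put $b_\phi=b^P_{\phi^\downarrow}$. Summation by parts and the rearrangement inequality give
$$\phi\cdot x+b_\phi\ \le\ \sum_k\phi^\downarrow_kx_{(k)}+b_\phi\ =\ |x|+A^P_{\phi^\downarrow}(x),$$
with equality for a suitable permutation. Hence $V_L=|x|+W_P$.

Choose $\eta>0$ smaller than $\rho(P)$ and smaller than $\min_{\phi\in\Phi}\gamma(\phi)/2$. Then (i) follows from (a).

Assume the hypotheses of (ii). Then $s_1=1+O(1/L)$, and (b) applies to $\phi^\downarrow$. So, for large $L$, the sorted vector $\theta^L(x)$ is within $\delta(\phi)$ of $\phi^\downarrow$. It remains to check that $\phi$ is arranged in the same order as $x$.

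Write $\gamma=\gamma(\phi)$. Since $\delta(\phi)\le\gamma/4$,
$$\phi^\downarrow_k>\phi^\downarrow_{k+1}\quad\Longrightarrow\quad x_{(k)}-x_{(k+1)}\ge e^{\gamma L/2}-1 .$$
With $k(c)=\#\{i:\phi_i>c\}$, we have
$$\sum_k\phi_k^\downarrow x_{(k)}-\phi\cdot x=\int_0^1\Big[\sum_{k\le k(c)}x_{(k)}-\sum_{i:\,\phi_i>c}x_i\Big]\,dc .$$
The integrand is nonnegative.

Suppose that, for some $c$, the set $\{i:\phi_i>c\}$ does not index the $k(c)$ largest coordinates of $x$. Then the integrand is at least $e^{\gamma L/2}-1$ on an interval of length at least $\gamma$. For large $L$ the integral exceeds $e^{\eta L}$, which contradicts the hypothesis of (ii). So $\phi$ and $x$ are arranged in the same order, and (ii) follows. ∎

### A.7. Proof of Theorem 1

Apply Proposition 4 to the function $\delta$ from Proposition 3. The set $\Phi$ is finite. So there are a common constant $C$ and an integer $L_0$ for which both propositions hold for all $\phi\in\Phi$ and all $L\ge L_0$.

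For integers $L\ge L_0$ and $\phi\in\Phi$, define
$$w_{L,\phi}(x)=(1-\varepsilon)\Big[L\big(\phi\cdot x+b_\phi(L)\big)-\sum_{j=1}^Le^j\Big],$$
$$T_{L,\phi}(x)=e^{w_{L,\phi}(0)}\,G_{L,\phi}(x),\qquad F=\sum_{L\ge L_0}\ \sum_{\phi\in\Phi}T_{L,\phi}.$$
By (7), $|\log T_{L,\phi}-w_{L,\phi}|\le CL$. Put $u_L(r)=(1-\varepsilon)\sum_{j=1}^L(r-e^j)$. By Proposition 4(i),
$$u_L(|x|)\le\max_{\phi\in\Phi}w_{L,\phi}(x)\le u_L(|x|)+Le^{(1-\eta)L}. \tag{10}$$
In particular, the series defining $F$ converges at every $x$.

**The drift of $F$.** Let $x\in\mathcal C$ be large. Put $n=\lfloor\log|x|\rfloor$ and $w^*=\max_{L,\phi}w_{L,\phi}(x)$.

By (2), the total jump rate at $x$ is at most $e^{Cn}$. A jump changes $w_{L,\phi}$ by at most $CL$. Hence, for every pair $(L,\phi)$,
$$T_{L,\phi}(x)+|\mathcal LT_{L,\phi}(x)|\le\exp\{w_{L,\phi}(x)+C(L+n)\}. \tag{11}$$

Call a pair *valid* if $|L-n|\le1$ and $\|\theta^L(x)-\phi\|_\infty\le\delta(\phi)$. We show that all other pairs are negligible.

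First suppose that $|L-n|\ge2$. The terms $|x|-e^j$ are nonnegative for $j\le n$ and negative for $j>n$. Keeping only the term $j=n-1$ if $L<n$, or the term $j=L$ if $L>n$, we obtain
$$u_n(|x|)-u_L(|x|)\ge\tfrac12(1-\varepsilon)\,e^{\max(L,n)}.$$
By (10), for large $n$,
$$w_{L,\phi}(x)\le w^*-\tfrac14(1-\varepsilon)\,e^{\max(L,n)}.$$

Next suppose that $|L-n|\le1$ but the pair is not valid. Proposition 4(ii) gives
$$w_{L,\phi}(x)\le w^*-(1-\varepsilon)Le^{\eta L}.$$

It follows that, for large $n$, the right side of (11) summed over all pairs that are not valid is at most $\exp\{w^*-e^{\eta n/2}\}$. It also follows that $w^*$ is attained by a valid pair.

There are at most $3|\Phi|$ valid pairs. By (8), each has $\mathcal LT_{L,\phi}(x)\le-e^{-CL}T_{L,\phi}(x)$. Therefore
$$|\log F(x)-w^*|\le Cn,\qquad \mathcal LF(x)\le-e^{w^*-Cn}+\exp\{w^*-e^{\eta n/2}\}.$$
Finally, $u_L(|x|)$ is maximised at $L=n$, and $w^*$ is attained with $|L-n|\le1$. So (10) gives
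$$w^*=u_n(|x|)+o(|x|)=(1-\varepsilon)|x|\log|x|+O(|x|).$$

We conclude that, for all $x\in\mathcal C$ outside a finite set,
$$\log F(x)=(1-\varepsilon)|x|\log|x|+O(|x|),\qquad \mathcal LF(x)\le-|x|^{-C}F(x). \tag{12}$$

**Parts (i) and (ii).** By (12), $F$ has finite sublevel sets on $\mathcal C$. Outside a finite set, it also satisfies $\mathcal LF\le-H$, where
$$H(x)=\max\big\{1,\ \exp\{(1-2\varepsilon)|x|\log(1+|x|)\}\big\}.$$
Lemma 3 gives (i) and shows that $\sum_x\pi(x)H(x)<\infty$. Since $\varepsilon\in(0,1)$ was arbitrary, (ii) follows.

**Part (iii).** Take $\varepsilon=1/2$, and let $C\ge1$ be the constant in (12). It now depends only on the reaction graph. The function
$$\psi(s)=\big[\log(s+e^{C+1})\big]^{C+1}$$
is increasing and concave on $[0,\infty)$.

For large $x$ we have $\log F(x)\ge|x|$ and $F(x)\ge e^{C+1}$. Concavity and (12) then give
$$\mathcal L(\psi\circ F)(x)\le\psi'(F(x))\,\mathcal LF(x)\le-\frac{C+1}{2}\,\big(\log F(x)\big)^{C}|x|^{-C}\le-1 .$$
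By Lemma 3, some finite set $A\subset\mathcal C$ is reached from $x$ in mean time at most $\psi(F(x))$. By (12), this is $O\big((1+|x|)^{2C+2}\big)$.

By positive recurrence, the mean time to reach $x^\circ$ from $A$ is bounded. The strong Markov property gives (iii) with $p=2C+2$. ∎

## Appendix B. Auxiliary Lemmas

**Lemma 1 (Dickson 1913).** *Every infinite sequence $x^1,x^2,\dots$ in $\mathbb Z_+^k$ has indices $i<j$ with $x^i\le x^j$ coordinatewise. Consequently, every subset of $\mathbb Z_+^k$ has finitely many minimal elements, and every ascending sequence of upward-closed subsets is eventually constant.*

The next lemma is a form of Cousin's covering lemma.

**Lemma 2.** *Let $u>0$, and let $\rho:[0,u]\to(0,\infty)$ be any function. There are points $0=v_0<\sigma_1<v_1<\dots<\sigma_J<v_J=u$ such that $\sigma_i-v_{i-1}<\rho(v_{i-1})$ and $v_i-\sigma_i<\rho(v_i)$ for $1\le i\le J$.*

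*Proof.* Decrease $\rho$ so that the interval $(v-\rho(v),v+\rho(v))$ contains $0$ only if $v=0$, and contains $u$ only if $v=u$. Choose a finite subcover of $[0,u]$ with no redundant interval. Its centres can be listed as $0=v_0<\dots<v_J=u$.

No chosen interval contains another. So the left endpoints and the right endpoints occur in the same order as the centres. Consecutive intervals must overlap, since otherwise the right endpoint of the earlier one would be uncovered. Each overlap meets $(v_{i-1},v_i)$, and we take $\sigma_i$ in this intersection. ∎

The last lemma is the Foster–Lyapunov criterion. It follows from Theorems 2.1 and 4.2 of Meyn and Tweedie (1993), together with Dynkin's formula.

**Lemma 3.** *Consider an irreducible continuous-time Markov chain on a countable set, with generator $\mathcal L$ and finitely many transitions out of each state. Suppose that $F\ge0$ has finite sublevel sets, that $H\ge1$, and that $\mathcal LF\le-H$ outside a finite nonempty set $A$. Then:*

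- *the chain is non-explosive and positive recurrent;*
- *its stationary distribution satisfies $\sum_x\pi(x)H(x)<\infty$;*
- *the mean hitting time of $A$ from $x$ is at most $F(x)$.*
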